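\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Almost sure resolution into standing waves]{Resolution into standing waves for almost every localized nonlinear Schr\"odinger equation in dimension three}
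\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the long time behavior of
\[ i\partial_t u=-\Delta u+f(x,|u|^2)u,\qquad x\in\R^3, \]
where $f$ has compact support in $x$. We add a time-independent Gaussian random term to a given nonlinearity. With probability one, every solution that is bounded in $H^1$ then approaches, in $\dot H^1$ and after subtraction of a free wave, the set of standing waves. For radial solutions the random term may be a real-analytic function times a fixed cutoff. Without symmetry it may be of Gevrey class~$3$. The solutions need not be small, and nothing is assumed about embedded eigenvalues, threshold resonances or the Fermi golden rule. The proof compares the metric entropy of the solutions that do not radiate with that of the nonlinearity.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Consider the nonlinear Schr\"odinger equation
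\begin{equation}\label{eq:nls}
i\partial_t u=-\Delta u+f(x,|u|^2)u,\qquad x\in\R^3,
\end{equation}
where $f=f(x,s)$ is real-valued. It conserves the $L^2$ norm and the energy
\[ E(u)=\frac12\int|\nabla u|^2\,dx+\frac12\int\!\!\int_0^{|u|^2}f(x,s)\,ds\,dx. \]
A \emph{standing wave} is a solution $e^{i\mu t}Q$ with $\mu\in\R$ and $Q\in H^1$. We allow $Q=0$. If $Q$ is real and $\mu>0$, linearization leads to the matrix operator
\[
\calH=\begin{bmatrix}-\Delta+\mu-V_1&-V_2\\ V_2&\Delta-\mu+V_1\end{bmatrix},
\]
where $V_2=-Q^2\,\partial_sf(x,Q^2)$ and $V_1=V_2-f(x,Q^2)$. We write $L_\pm=-\Delta+\mu-V_1\mp V_2$.

Erdo\u{g}an and Schlag~\cite{ES} obtained $L^2$ bounds and $L^1\to L^\infty$ expansions for $e^{it\calH}$, allowing resonances and eigenvalues at the thresholds $\pm\mu$. They assumed two positivity conditions and the absence of embedded eigenvalues, and they asked what can be done without these assumptions. The purpose of such linear estimates is to show that a solution of the nonlinear equation splits into a standing wave and a free wave.

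Theorems of that kind are known for small solutions, see Tsai, Yau~\cite{TY}, Soffer, Weinstein~\cite{SW} and Cuccagna, Maeda~\cite{CM1}. They are also known near stable ground states, see Buslaev, Perelman~\cite{BP}, Cuccagna~\cite{Cuc} and the survey~\cite{CM2}. They require spectral hypotheses and, if there are internal modes, the nonlinear Fermi golden rule of Sigal~\cite{Sig}. Embedded eigenvalues have recently been excluded for ground states in one dimension by Collot, Germain, Pacherie~\cite{CGP}, for the cubic ground state in $\R^3$ by Li, Yang~\cite{LY}, and for pure power ground states in all dimensions by Kim~\cite{Kim}.

The splitting is expected to hold for solutions of any size, provided the equation is generic. See Soffer~\cite{Sof}, and the global attractor conjecture of Komech~\cite{Kom}, \cite{CKK}. The latter has been verified for certain Klein--Gordon and Dirac models in which the nonlinearity acts at points or through mean fields, beginning with Komech, Komech~\cite{KK}. For Schr\"odinger equations, Tao~\cite{Tao1}, \cite{Tao2}, \cite{Tao3} and Liu, Soffer~\cite{LS} split large solutions into a free wave and a localized or weakly localized remainder. Those results leave open whether the remainder is a standing wave.

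In this paper we show that it is, for {\bf almost every} nonlinearity that is localized in space. Fix $R>0$ and let $B=\{|x|<R\}$. Call $f$ \emph{admissible} if it is smooth and real on $\R^3\times[0,\infty)$, vanishes for $x\notin B$, and satisfies
\begin{equation}\label{eq:adm}
|f|+|\nabla_xf|+(1+s)|\partial_sf|\le C(1+s).
\end{equation}
An example is $f=V(x)+W(x)s$, with $V,W\in C_c^\infty(B)$ of any size and sign. We work in two settings, indexed by $q\in\{1,3\}$. If $q=1$, all nonlinearities and solutions are radial in $x$, and $z(x):=|x|^2/R^2$. If $q=3$, no symmetry is imposed, and $z(x):=x/R$. Let $\T=\R/2\pi\Z$.

\medskip
\noindent{\bf Assumptions}:\\
B1) $\calP$ is a finite-dimensional real vector space of admissible functions.\\
B2) $\chi$ is smooth and radial, positive in $B$ and zero outside $B$, and
\[
g(x,s)=\chi(x)\,\sigma\,G(z(x),\sigma),\qquad \sigma=\frac{s}{1+s}.
\]
B3) $G$ is the random function on $\T^{q+1}$ given by
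\[
G(w)=\sum_{n\in\Z^{q+1}}a_n\gamma_n\,(\cos n\cdot w+\sin n\cdot w),
\]
where the $\gamma_n$ are independent standard real Gaussians. The $a_n$ decay faster than any power of $|n|$, and $a_n\ge c\exp(-A|n|^{1/q})$ for some $c,A>0$.
\medskip

Let $\calS_e$ be the set of standing wave profiles $Q$ with $E(Q)=e$ (radial ones if $q=1$). We say that a solution $u\in C([0,\infty);H^1)$ \emph{resolves} if there is $u_+\in H^1$ such that
\begin{equation}\label{eq:res}
\lim_{t\to\infty}\dist_{\dot H^1}\big(u(t)-e^{it\Delta}u_+,\ \calS_e\big)=0,\qquad e=E(u)-\tfrac12\|\nabla u_+\|_2^2.
\end{equation}
In that case $u(t)$ approaches $\calS_e$ in $H^1$ on every ball.

Our first theorem covers $a_n=e^{-A|n|}$ with $A$ arbitrarily large. For this choice $G$ is almost surely real-analytic, and extends to a complex strip of width $A$.

\begin{theorem}\label{T:radial}
Assume B1)--B3) with $q=1$. With probability one, the following holds simultaneously for all $f_0\in\calP$ and all real $\kappa\ne0$. Every radial solution of \eqref{eq:nls} with $f=f_0+\kappa g$ that is bounded in $H^1$ on $[0,\infty)$ resolves.
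\end{theorem}

The second theorem removes the symmetry. It covers $a_n=\exp(-A|n|^{1/3})$, for which $G$ is of Gevrey class $3$.

\begin{theorem}\label{T:general}
Assume B1)--B3) with $q=3$. With probability one, the following holds simultaneously for all $f_0\in\calP$ and all real $\kappa\ne0$. Every solution of \eqref{eq:nls} with $f=f_0+\kappa g$ that is bounded in $H^1$ on $[0,\infty)$ resolves.
\end{theorem}

If $f_0$ is bounded below, then all $H^1$ solutions are global and bounded, so all of them resolve. The null set does not depend on $f_0$ or $\kappa$. Thus almost every finite-parameter family of this form contains no exceptional equation at all, and in this sense the exceptions have infinite codimension. Some perturbation is needed: if $f=V(x)$ and $-\Delta+V$ has two distinct eigenvalues, a sum of two bound states does not resolve. Since $g(x,0)=0$, the perturbation does not alter the linear part of the equation, which may have a resonance or an eigenvalue at zero energy.

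Near a stable standing wave we obtain convergence to a single orbit. The next statement allows $\calH$ to have embedded eigenvalues, threshold resonances and eigenvalues, and any number of internal modes.

\begin{cor}\label{C:stab}
On the event of Theorem~\ref{T:radial} or Theorem~\ref{T:general}, let $Q\ne0$ be a real standing wave profile with frequency $\mu>0$ that is orbitally stable in $H^1$. Suppose that $\ker L_-$ is spanned by $Q$, that $L_+$ is invertible, and that $\la L_+^{-1}Q,Q\ra\ne0$. Let $Q_\omega$ be the branch of profiles through $Q=Q_\mu$. If $u(0)$ is close to $Q$ in $H^1$, then there are $\omega_+$, $u_+\in H^1$ and a real function $\vartheta$ such that
\[ \|u(t)-e^{i\vartheta(t)}Q_{\omega_+}-e^{it\Delta}u_+\|_{\dot H^1}\to0\quad\text{as } t\to\infty. \]
For $q=1$, everything is restricted to radial functions.
\end{cor}

The proof is a counting argument. Following Tao~\cite{Tao1}, \cite{Tao2}, we reduce matters in Section~\ref{sec:gen} to solutions which neither emit nor absorb radiation. In Section~\ref{sec:entropy} we show that, \emph{given the nonlinearity}, such a solution is determined to accuracy $\eps$ by $o(\log^{q+1}(1/\eps))$ bits, in a code which does not depend on the nonlinearity. In Section~\ref{sec:rad} we show that if its modulus is not stationary, then the absence of radiation at frequencies of size $K$ determines $2K$ real coordinates of $G$ to about the same accuracy. For $\log(1/\eps)\sim K^{1/q}$, a given code is therefore compatible with $G$ with probability at most $\exp(-2K^{1+1/q})$, while there are only $\exp(o(K^{1+1/q}))$ codes.

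The little $o$ is what allows analytic nonlinearities. The obstacle to it is the threshold of the continuous spectrum, which gives the equation a memory that decays only like a power of time. We deal with this by re-encoding the whole past once on each dyadic time scale.

Slaving high frequencies to a few parameters, and covering by successive refinement, are ideas from dissipative dynamics, see Foia\c{s}, Prodi~\cite{FP}, Ladyzhenskaya~\cite{Lad} and Hale, Raugel~\cite{HR}. The entropy bounds for smooth and holomorphic functions go back to Kolmogorov, Tikhomirov~\cite{KT}. Mandache~\cite{Man} compared the entropy of data with that of coefficients to prove instability in an inverse problem.

Finally, we point out what is not proved. The theorems do not identify any particular good nonlinearity, and they do not cover translation invariant equations such as the pure power NLS. Both the compact support and the $x$-dependence of $G$ are used. The convergence in \eqref{eq:res} does not exclude mass that spreads slowly at zero energy, so we make no claim in $L^2$. We do not know whether Theorem~\ref{T:general} holds for analytic $G$.

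\section{Nonradiative solutions: Generalities}
\label{sec:gen}

In this section $f$ is admissible, and $F=f(x,|u|^2)u$. All bounds are uniform when $f$ ranges over a \emph{bounded family}, by which we mean a set that is bounded in $C^\infty_{\rm loc}$ and satisfies \eqref{eq:adm} with a fixed constant.

We use the standard $H^1$ theory, including uniqueness in $L^\infty_tH^1$, see \cite[Chapter~4]{Caz}. If $\sup_t\|u(t)\|_{H^1}\le M$, the Strichartz estimates bound $u$ in $L^3_tW^{1,18/5}_x\subset L^3_tL^\infty_x$ on each unit interval. Hence $F$, which is supported in $\bar B$, is bounded in $L^\infty_tL^2_x$, and also in $L^{3/2}_tH^1_x$ on each unit interval. The kernel of $e^{it\Delta}$ is
\[ k(t,x,y)=(4\pi it)^{-3/2}e^{i(x-y)^2/4t}. \]
For $F\in L^\infty_tL^2_x$ supported in $\bar B$, the integral
\[ \calK F(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds \]
therefore converges absolutely in $L^2+L^\infty$. A solution $U$ of \eqref{eq:nls} that is defined on $\R$ and bounded in $H^1$ is called \emph{nonradiative} if, for all $t$,
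\begin{equation}\label{eq:nonrad}
U(t)=\calK F(t)=i\int_t^\infty e^{i(t-s)\Delta}F(s)\,ds.
\end{equation}
Testing against Schwartz functions shows that then $e^{-it\Delta}U(t)\rightharpoonup0$ as $t\to\pm\infty$.

\begin{lemma}\label{L:limit}
i) Let $f_n\to f$ in $C^\infty_{\rm loc}$ within a bounded family, and let $U_n$ be nonradiative solutions for $f_n$ with a common $H^1$ bound. Then a subsequence converges, weakly in $H^1$ at each time, to a nonradiative solution for $f$.

ii) Let $u$ be a solution that is bounded in $H^1$ on $[0,\infty)$. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$. Every sequence of times tending to infinity has a subsequence $t_n$ such that $u(t_n+t)\rightharpoonup U(t)$ for all $t$, where $U$ is nonradiative. Moreover,
\begin{equation}\label{eq:strong}
\|u(t_n)-e^{it_n\Delta}u_+-U(0)\|_{\dot H^1}\to0,\qquad E(U(0))=E(u)-\tfrac12\|\nabla u_+\|_2^2.
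\end{equation}
\end{lemma}

\begin{proof}
In both cases the time derivatives are bounded in $H^{-1}$. So a subsequence converges weakly in $H^1$ at each time, and locally uniformly in time in $L^p_{\rm loc}$ for $p<6$. The nonlinear terms converge weakly in $L^2$, and the limit is a solution. For Schwartz $\phi$ we have $|\la F(s),e^{-i(t-s)\Delta}\phi\ra|\lesssim\la t-s\ra^{-3/2}$. Hence one can pass to the limit in \eqref{eq:nonrad}, which proves i).

The same bound gives the existence of $u_+$. With $v(t)=u(t)-e^{it\Delta}u_+$,
\begin{equation}\label{eq:two}
v(t)=i\int_t^\infty e^{i(t-s)\Delta}F(s)\,ds=e^{it\Delta}(u(0)-u_+)-i\int_0^te^{i(t-s)\Delta}F(s)\,ds.
\end{equation}
Free waves tend weakly to zero, so $U$ is nonradiative.

For \eqref{eq:strong} we use the double Duhamel argument of Tao. Let $w_n=v(t_n)-U(0)$. Both $w_n$ and $e^{-it_n\Delta}w_n$ tend weakly to zero in $H^1$. By the second formula in \eqref{eq:two},
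\[
\|\nabla w_n\|_2^2\le o(1)+\int_0^{t_n}\big|\la\nabla e^{-ib\Delta}w_n,\nabla F(t_n-b)\ra\big|\,db.
\]
Fix $b_0>1$. Local smoothing~\cite{CS} bounds $\nabla e^{-ib\Delta}w_n$ in $L^2_bH^{1/2}(B)$. Together with weak convergence, this shows that it tends to zero in $L^2([0,b_0];L^2(B))$, and hence in $L^3([0,b_0];L^2(B))$. So the integral over $[0,b_0]$ tends to zero. For $b>b_0$, write
\[ e^{-ib\Delta}w_n=i\int_0^\infty e^{-i(a+b)\Delta}\big(F(t_n+a)-F_U(a)\big)\,da, \]
where $F_U$ is the nonlinear term of $U$. Since $|\Delta_xk(t,x,y)|\lesssim|t|^{-5/2}$ for $x,y\in B$ and $|t|\ge1$, we get $|\Delta e^{-ib\Delta}w_n|\lesssim b^{-3/2}$ on $B$. The integral over $b>b_0$ is therefore $O(b_0^{-1/2})$. This proves the first claim in \eqref{eq:strong}. The second follows from the first, from $e^{it_n\Delta}u_+\rightharpoonup0$, and from the convergence of $u(t_n)$ in $L^4(B)$.
\end{proof}

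\begin{lemma}\label{L:reg}
A nonradiative solution $U$ is smooth. Each of its derivatives is bounded on $\R\times B'$ for every ball $B'$, in terms of $B'$, $\sup_t\|U(t)\|_{H^1}$ and the bounded family containing $f$.
\end{lemma}

\begin{proof}
We may assume $B'\supset2B$. Split $\calK=\calK_\lambda+\calK^\lambda$ by a smooth cutoff in $t-s$, so that $t-s\le\lambda$ in $\calK_\lambda$ and $t-s\ge\lambda/2$ in $\calK^\lambda$. By the formula for $k$, each derivative of $\calK^\lambda F$ is bounded on $\R\times B'$ by a constant depending on $\lambda$.

Let $D=\sup_t\|U(t+h)-U(t)\|_{L^2(B')}$. We have
\[ \|F(t+h)-F(t)\|_2\lesssim(1+\|U(t)\|_\infty^2+\|U(t+h)\|_\infty^2)\,D. \]
The $L^3_tL^\infty_x$ bound gives $D\le C\lambda^{1/3}D+C_\lambda|h|$. Taking $\lambda$ small, we see that $\partial_tU$ is bounded in $L^2$ on every ball. By the equation, $U$ is bounded in $H^2$ on every ball.

Suppose that $U$ is bounded in $H^j$ on every ball, where $j\ge2$. For small $h\in\R^3$, let $D=\sup_t\|U(t,\cdot+h)-U(t)\|_{H^j(2B)}$. Since $H^j$ is an algebra and is preserved by smooth functions, $\|F(t,\cdot+h)-F(t)\|_{H^j}\lesssim D+|h|$. Thus $D\le C\lambda(D+|h|)+C_\lambda|h|$, and $U$ is bounded in $H^{j+1}(2B)$. Then $F$ is bounded in $H^{j+1}$, and $U=\calK F$ is bounded in $H^{j+1}$ on every ball. Time derivatives are obtained from the equation.
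\end{proof}

\begin{lemma}\label{L:static}
If $U$ is nonradiative and $\partial_t|U|^2=0$ on $\R\times B$, then $U$ is a standing wave.
\end{lemma}

\begin{proof}
The potential $W=f(x,|U|^2)$ is smooth, compactly supported and independent of $t$. Thus $U(t)=e^{-itH}U(0)$ with $H=-\Delta+W$. It is classical that $H$ has finitely many eigenvalues and no singular continuous spectrum, and that its wave operators are complete, see \cite{Ag}, \cite{RS}. Let $P_c$ be the projection onto its continuous subspace. Then $e^{-it\Delta}U(t)$ converges weakly, as $t\to\infty$, to a function of norm $\|P_cU(0)\|_2$. Hence $P_cU(0)=0$.

Unless $U=0$, it follows that $U=\sum_{j=1}^Je^{-iE_jt}\phi_j$ with $E_1<\dots<E_J$ and nonzero eigenfunctions $\phi_j$. If $J>1$, the coefficient of $e^{i(E_J-E_1)t}$ in $|U|^2$ is $\phi_1\bar\phi_J$, and it must vanish in $B$. This is impossible, since by unique continuation each $\phi_j$ is nonzero on a dense open set.
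\end{proof}

By Lemmas~\ref{L:limit} and~\ref{L:static}, Theorems~\ref{T:radial} and~\ref{T:general} will follow once we show that, almost surely, every nonradiative solution has a stationary modulus in $B$.

\section{Entropy estimates}
\label{sec:entropy}

In this section $C$ depends only on $R$. A $\delta$-\emph{net} of a set is a finite subset that comes within $\delta$ of each of its points. The \emph{entropy} of the net is the logarithm of its cardinality. We need the following volume bound. Suppose that a subset of a normed space lies in the ball of radius $b$ about the origin, and within $\delta\le b$ of a subspace of complex dimension $d$. Then it has a $4\delta$-net with entropy at most
\begin{equation}\label{eq:vol}
2d\log(3b/\delta).
\end{equation}
Indeed, a $4\delta$-separated subset gives rise to a $2\delta$-separated subset of the ball of radius $2b$ in the subspace.

\subsection{Free waves}
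For $0<\theta<1$ define the polydiscs
\[ \Pi=\Pi(t_0,\ell,\varrho)=\{(t,x)\in\C\times\C^3:|t-t_0|\le\ell,\ |x_j|\le\varrho\},\qquad \Pi_\theta=\Pi(t_0,\theta^2\ell,\theta\varrho). \]
Let $\calW(\Pi)$ be the space of continuous functions on $\Pi$ that are holomorphic in the interior and solve $i\partial_tw=-\Delta w$, with the supremum norm. If $q=1$ we require them to be radial for real $x$. The kernel $k$ is holomorphic for $\re t\ne0$, and
\begin{equation}\label{eq:kbound}
|k(t,x,y)|\le|t|^{-3/2}e^{3\varrho^2/|t|}\qquad\text{if } |x_j|\le\varrho,\ \varrho\ge R,\ y\in B.
\end{equation}

\begin{lemma}\label{L:free}
Let $\theta\le9/10$.

i) For each $n\ge1$ there is a space of polynomials, of dimension at most $Cn^q$, that approximates each $w\in\calW(\Pi)$ uniformly on $\Pi_\theta$ to within $10\,\theta^n\sup_\Pi|w|$.

ii) For $\nu\ge1$, the unit ball of $\calW(\Pi)$ has an $e^{-\nu}$-net in the supremum norm on $\Pi_\theta$ with entropy at most $C\nu(1+\nu/|\log\theta|)^q$.
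\end{lemma}

\begin{proof}
For $(t,x)\in\Pi_\theta$, expand $w(t_0+\zeta^2(t-t_0),\zeta x)=\sum_j\zeta^jw_j(t,x)$ in the disc $|\zeta|<1/\theta$. Cauchy's estimate gives $|w_j|\le\theta^j\sup_\Pi|w|$. Each $w_j$ is a polynomial solution of the free equation, so it is determined by $w_j(t_0,\cdot)$. This is a homogeneous polynomial of degree $j$, and a multiple of $|x|^j$ if $q=1$. Keeping the terms with $j<n$ proves i). Part ii) follows from i) and \eqref{eq:vol}.
\end{proof}

\subsection{The nonlinear equation}
Let $\hh=L^2(B)$ if $q=3$, and let $\hh$ be its radial subspace if $q=1$. Denote the norm by $\|\cdot\|$. From now on $\calK$ acts on $\hh$-valued functions, by extension by zero and restriction to $B$. Given $L$ and $M$, consider all pairs $(\calN,U)$ such that $\calN:\hh\to\hh$ is $L$-Lipschitz, $\calN(0)=0$, and $U\in C(\R;\hh)$ satisfies
\[ U=\calK\calN(U),\qquad \sup_t\|U(t)\|\le M. \]

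\begin{proposition}\label{P:code}
Given $L,M,T_0,\eta>0$, there is $C_1$ with the following property. For all sufficiently small $\eps$, these pairs can be divided into at most $\exp(\eta\log^{q+1}(1/\eps))$ classes so that any two pairs in one class satisfy
\begin{equation}\label{eq:code}
\sup_{|t|\le T_0}\|U(t)-U'(t)\|\le\eps+C_1\sup_{v\in\hh}\|\calN(v)-\calN'(v)\|.
\end{equation}
\end{proposition}

\begin{proof}
Let $T=2^m$. Let $N$ be a power of two that is large in terms of $R$, $L$ and $T$, and set
\[ \rho(t)=M\min\{1,(|t|/T)^N\},\qquad t\le-1. \]
For $\varphi\in L^\infty([-T,-1);\hh)$, let $U_\varphi$ be the unique bounded solution of the Volterra equation
\[ U_\varphi=\varphi+\calK\calN(U_\varphi)\ \text{ on }[-T,-1),\qquad U_\varphi=0\ \text{ on }(-\infty,-T). \]
We claim that there is a set $\Phi$, independent of $(\calN,U)$, with
\begin{equation}\label{eq:Phi}
\log\#\Phi\le CmN^{q+1},
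\end{equation}
such that each pair admits some $\varphi\in\Phi$ with
\begin{equation}\label{eq:track}
\|U(t)-U_\varphi(t)\|\le\rho(t)\qquad\text{for all } t<-1.
\end{equation}

Assume this for the moment. Translate time so that $[-T_0,T_0]$ becomes the interval $[-2T_0-2,-2]$, and take $T\ge(2T_0+2)^2$. Then $\rho\le MT^{-N/2}$ on this interval. Let $N$ be the least power of two with $2MT^{-N/2}\le\eps$, so that $N\le Cm^{-1}\log(1/\eps)$ for small $\eps$. The right side of \eqref{eq:Phi} is at most $Cm^{-q}\log^{q+1}(1/\eps)$, and we fix $m$ so large that $Cm^{-q}\le\eta$. Classify the pairs by $\varphi$. By Gronwall's inequality, the solutions $U_\varphi$ for $\calN$ and for $\calN'$ differ by at most $Te^{LT}\sup\|\calN-\calN'\|$. This gives \eqref{eq:code}.

It remains to prove the claim. Put $D=\calN(U)-\calN(U_\varphi)$, so that
\[ U-U_\varphi=\calK D-\varphi\qquad\text{on }[-T,-1). \]
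Divide $[-T,-1)$ into the windows $J_a=[-2^{a+1},-2^a)$, $0\le a<m$. Divide $J_a$ into dyadic intervals of length $2^a/N$, which we call atoms. We define $\varphi$ on one atom after another, from left to right. The inductive hypothesis is that \eqref{eq:track}, and hence $\|D\|\le L\rho$, holds before the current atom. This is true for $t<-T$. Let $\rho_*$ be the infimum of $\rho$ on the current atom.

For $t\in J_a$ and dyadic $\lambda\in[2^a/N,2^a]$, let $s_\lambda$ be the left endpoint of the dyadic interval of length $\lambda$ that precedes the one containing $t$. Then $s_{2^a}=-3\cdot2^a$, and $s_\lambda-s_{2\lambda}\in\{\lambda,2\lambda\}$. We split the integral defining $\calK D(t)$ according to
\[ (-\infty,t)=(-\infty,-3\cdot2^a)\ \cup\bigcup_{2^a/N\le\lambda<2^a}[s_{2\lambda},s_\lambda)\ \cup\ [s_{2^a/N},t). \]
The function $\varphi$ will be the sum of approximations to all pieces but the last.

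\medskip
{\bf Step 1: The remote past.}
Let $\Pi^a=\Pi(0,\frac52\,2^a,2^{1+a/2}R)$ and $\theta^2=4/5$. Then $\Pi^a_\theta$ contains both $J_a\times B$ and $\Pi^{a-1}$. Define
\[ w_a(t)=-i\int_{-\infty}^{-3\cdot2^a}e^{i(t-s)\Delta}D(s)\,ds\quad(a<m),\qquad w_m=p_m=0. \]
On entering $J_a$, we choose $p_a\in\calW(\Pi^a)$ with
\begin{equation}\label{eq:far}
\sup_{\Pi^a_\theta}|w_a-p_a|\le\tfrac14|B|^{-1/2}\rho(-2^a),
\end{equation}
as follows. On $\Pi^a$ we have $|t-s|\ge|s|/6$ in the integral. So \eqref{eq:kbound} shows that $w_a\in\calW(\Pi^a)$ and that $|w_a-w_{a+1}|\le CL\rho(-6\cdot2^a)$ there. By \eqref{eq:far} for $a+1$,
\[ \sup_{\Pi^a}|w_a-p_{a+1}|\le C(1+L)6^N\rho(-2^a). \]
By Lemma~\ref{L:free} ii), the ball of this radius in $\calW(\Pi^a)$ has a net with the accuracy required in \eqref{eq:far} and with entropy at most $CN^{q+1}$. We fix such a net in advance and choose $p_a-p_{a+1}$ from it. Using $p_a$ in place of $w_a$ on $J_a$ produces an error of at most $\rho_*/4$ in $\hh$.

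\medskip
{\bf Step 2: Intermediate lags.}
Let $I\subset J_a$ be a dyadic interval of length $\lambda=\nu2^a/N$, where $\nu\in\{1,2,4,\dots,N/2\}$. The interval $I^\flat=[s_{2\lambda},s_\lambda)$ is the same for all $t\in I$, and it ends at distance $\lambda$ before $I$. On $I^\flat$,
\[ \rho\le(1+4\lambda2^{-a})^N\inf_I\rho\le e^{4\nu}\inf_I\rho. \]
Let $A_I:L^\infty(I^\flat;\hh)\to L^\infty(I;\hh)$ be the corresponding part of $\calK$. By unitarity, $\|A_I\|\le2\lambda$. Let $t_I$ be the midpoint of $I$ and $\Pi=\Pi(t_I,\lambda,2R)$. By \eqref{eq:kbound}, the image under $A_I$ of an element of the unit ball extends to an element of $\calW(\Pi)$ of norm at most $C\lambda e^{C/\lambda}$. Also $I\times B\subset\Pi_\theta$ for $\theta^2=1/2$.

By Lemma~\ref{L:free} i), the image of the unit ball thus lies within $\frac14\lambda e^{-5\nu}$ of a subspace of dimension at most $C(\nu+1/\lambda)^q$. By \eqref{eq:vol} it has a $\lambda e^{-5\nu}$-net with entropy at most
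\[ C\nu(\nu+1/\lambda)^q\le C\nu(\nu+N/\nu)^q. \]
Fix such a net in advance, and multiply it by $Le^{4\nu}\inf_I\rho$. On entering $I$, choose from it an approximation to $A_ID$. The error is at most
\[ L\lambda e^{-\nu}\inf_I\rho\le\frac{LT}N\,\nu e^{-\nu}\inf_I\rho. \]
The current atom lies in one interval $I$ for each $\nu$. So the total error on it is at most $CLTN^{-1}\rho_*\le\rho_*/4$. There are $N/\nu$ intervals for each $\nu$, and the total entropy spent on $J_a$ is at most
\[ \sum_\nu\frac N\nu\,C\nu(\nu+N/\nu)^q\le CN^{q+1}. \]

\medskip
{\bf Step 3: The shortest lags.}
The interval $[s_{2^a/N},t)$ has length at most $T/N$. It lies in the current atom and the dyadic interval of the same length before it, where $\rho\le e^2\rho_*$. If $X$ is the supremum of $\|U-U_\varphi\|$ on the current atom, we obtain
\[ X\le\frac{\rho_*}2+\frac{LT}N\max\{X,e^2\rho_*\}. \]
Hence $X\le\rho_*$, since $N$ is large. This closes the induction. The function $\varphi$ is determined by the choices made in Steps 1 and 2, and the nets do not depend on $(\calN,U)$. Summing over the $m$ windows gives \eqref{eq:Phi}.
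\end{proof}

\section{Radiation at high frequencies}
\label{sec:rad}

Fix a norm on $\calP$, an integer $M\ge1$ and a point $x_0\in B\setminus\{0\}$. Let $\calX=\calX(M,x_0)$ be the set of all $(\gamma,f_0,\kappa,U)$ such that
\[ |\gamma_n|\le M\la n\ra\ \text{ for all } n,\qquad \|f_0\|\le M,\qquad M^{-1}\le|\kappa|\le M, \]
and $U$ is a nonradiative solution for $f=f_0+\kappa g$ with
\[ \sup_t\|U(t)\|_{H^1}\le M,\qquad \big|\partial_t|U|^2(0,x_0)\big|\ge M^{-1}. \]
These $f$ form a bounded family. By Lemmas~\ref{L:limit} and~\ref{L:reg}, $\calX$ is compact for coordinatewise convergence of $(\gamma,f_0,\kappa)$ and convergence of $U$ in $C^\infty_{\rm loc}$. For $T_0\ge16$ define
\[ w^\pm(t)=\int_{\pm s>T_0}e^{i(t-s)\Delta}F(s)\,ds. \]
Primes will denote quantities belonging to a second element of $\calX$.

\begin{lemma}\label{L:classes}
For each $\eta>0$ there are $T_0$ and $C_2$ with the following property. For all small $\eps$ and all $K\ge1$, the set $\calX$ is the union of at most
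\[ \exp\big(\eta\log^{q+1}(1/\eps)+C_2\sqrt K\big) \]
closed classes, in each of which any two elements satisfy
\begin{align}
&\|f_0-f_0'\|+|\kappa-\kappa'|\le\eps,\label{eq:c1}\\
&\sup_{|t|\le T_0}\|U(t)-U'(t)\|\le C_2\big(\eps+\|G-G'\|_\infty\big),\label{eq:c2}\\
&|w^\pm-(w^\pm)'|\le\eps\quad\text{on }\Pi(0,2,2R),\label{eq:c3}\\
&|U-U'|\le K^{-2}\quad\text{on }[-1,1]\times B.\label{eq:c4}
\end{align}
\end{lemma}

\begin{proof}
Condition \eqref{eq:c1} costs entropy $O(\log(1/\eps))$. By \eqref{eq:kbound}, the functions $w^\pm$ are bounded in $\calW(\Pi(0,T_0/2,R\sqrt{T_0}))$, uniformly in $T_0$. Lemma~\ref{L:free} ii) with $\theta=2/\sqrt{T_0}$ shows that \eqref{eq:c3} costs at most $C(\log T_0)^{-q}\log^{q+1}(1/\eps)$ for small $\eps$. Fix $T_0$ so that this is at most $\frac\eta3\log^{q+1}(1/\eps)$.

By Lemma~\ref{L:reg}, $|U|$ is uniformly bounded on $\R\times B$. Choose a fixed $\beta\in C_c^\infty(\R)$ that equals one on the range of $|U|^2$, and set $\calN(v)=\beta(|v|^2)f(x,|v|^2)v$. These maps are uniformly Lipschitz on $\hh$. Under \eqref{eq:c1} we have $\sup\|\calN-\calN'\|\lesssim\eps+\|G-G'\|_\infty$. Proposition~\ref{P:code}, with $\eta/3$ in place of $\eta$, gives \eqref{eq:c2}.

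A bounded set in $C^{16}$ of a box in $\R^4$ has a uniform $\delta$-net with entropy $O(\delta^{-1/4})$, see \cite{KT}. By Lemma~\ref{L:reg}, \eqref{eq:c4} therefore costs $O(\sqrt K)$. Take the common refinement of these partitions. All four inequalities persist when the classes are replaced by their closures.
\end{proof}

The next proposition takes the place of the Fermi golden rule. By a trigonometric polynomial of degree at most $d$ we mean one whose frequencies satisfy $|n|\le d$.

\begin{proposition}\label{P:rad}
There is a constant $\Lambda$, depending on $\calX$ but not on $\eta$, $T_0$ or $C_2$, with the following property. Let the integer $K$ be large in terms of $\calX$, $T_0$ and $C_2$. For each class in Lemma~\ref{L:classes} there is a real $2K$-dimensional space $\calY$ of trigonometric polynomials on $\T^{q+1}$, of degree at most $\Lambda K$, such that any two elements of the class satisfy
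\[ G-G'\in\calY\quad\Longrightarrow\quad\|G-G'\|_\infty\le K\eps. \]
\end{proposition}

\begin{proof}
The constants $r$, $c$ and $\Lambda$ below depend only on $\calX$. Implicit constants may also depend on $T_0$ and $C_2$, but not on $K$, $\eps$ or the class. We use the real pairing $\la v,v'\ra=\re\iint v\,\overline{v'}\,dx\,dt$ on $\R\times B$.

\medskip
{\bf Step 1: The space $\calY$.}
Fix an element of the class, with solution $U_*$, and let $\sigma_*=|U_*|^2/(1+|U_*|^2)$. By Lemma~\ref{L:reg} there are $0<r\le1/6$ and $c>0$ such that $\Omega=\{x:|z(x)-z(x_0)|\le r\}$ is a compact subset of $B\setminus\{0\}$, and
\[ |\partial_t\sigma_*|\ge c,\qquad|U_*|\ge c\qquad\text{on }[-5r,5r]\times\Omega. \]
Thus $(t,z)\mapsto w=(z,\sigma_*)$ is a change of variables on this set, and all derivatives of its inverse are uniformly bounded. For $q=1$ we use here that $U_*$ is radial.

Fix $\zeta\in C_c^\infty(-2r,2r)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-r,r]$. Fix a smooth function $b\ge0$ of $z(x)$, supported in the interior of $\Omega$, with $b(x_0)=1$. Let $\tau_j=\pi j/r$. For $\xi=(\xi_j)_{K<j\le2K}\in\C^K$, with Euclidean norm $|\xi|$, consider the free wave
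\[ \Psi_\xi(t,x)=\sum_j\xi_je^{-i\tau_jt}\,\frac{\sin(\sqrt{\tau_j}\,|x|)}{|x|}. \]
By orthogonality in $t$, we have $\|\Psi_\xi\|_{L^2([-1,1]\times B)}\lesssim|\xi|$. Also $|\Psi_\xi|\lesssim K^{1/2}|\xi|$ on $\Omega$. For large $K$,
\begin{equation}\label{eq:Gamma}
\Gamma(\xi):=\iint\zeta^2b\,\big(\re\Psi_\xi\bar U_*\big)^2\,dx\,dt\gtrsim|\xi|^2.
\end{equation}
To see this, write $2(\re\Psi_\xi\bar U_*)^2=|\Psi_\xi|^2|U_*|^2+\re\Psi_\xi^2\bar U_*^2$. The first term contributes at least a multiple of
\[ \sum_j|\xi_j|^2\int b\,\sin^2(\sqrt{\tau_j}\,|x|)\,dx\gtrsim|\xi|^2. \]
On $\Omega$, the function $\Psi_\xi^2$ is a sum of terms $c_l(x)e^{-i\tau_lt}$ with $2K<l\le4K$ and $|c_l|\lesssim|\xi|^2$. Two integrations by parts in $t$ show that the second term contributes $O(K^{-1}|\xi|^2)$.

Define a smooth function $Y_\xi$ on $\T^{q+1}$ by
\begin{equation}\label{eq:Y}
\chi(x)\,\sigma_*(t,x)\,Y_\xi\big(z(x),\sigma_*(t,x)\big)=\zeta(t)\,b(x)\,\re\big(\Psi_\xi\bar U_*\big)(t,x)
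\end{equation}
for $(t,x)\in[-5r,5r]\times\Omega$, and by zero off the image of this set. Then \eqref{eq:Y} holds on all of $[-5r,5r]\times B$. As a function of $w$, $Y_\xi$ is the real part of a sum of terms
\[ \xi_j\,\alpha_\pm(w)\exp\big(-i\tau_jt(w)\pm i\sqrt{\tau_j}\,|x|(w)\big). \]
The amplitudes $\alpha_\pm$ have compact support and uniformly bounded derivatives, and each derivative of the phases is $O(K)$. Choose $\Lambda$ so that the gradients of the phases are at most $\Lambda K/2$. Integration by parts then bounds the Fourier coefficients of $Y_\xi$ with $|n|>\Lambda K$ by $O(K^{1/2}|n|^{-10}|\xi|)$. Let $y_\xi$ be the part of the Fourier series with $|n|\le\Lambda K$. Using Bernstein's inequality for the last bound, we obtain
\begin{equation}\label{eq:y}
\|y_\xi-Y_\xi\|_\infty\lesssim K^{-1}|\xi|,\qquad\|y_\xi\|_\infty\lesssim K^{1/2}|\xi|,\qquad\|\nabla y_\xi\|_\infty\lesssim K^{3/2}|\xi|.
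\end{equation}
If $y_\xi=0$, then \eqref{eq:Y} and \eqref{eq:y} give $\Gamma(\xi)\lesssim K^{-1}|\xi|^2$, and so $\xi=0$. Hence $\calY=\{y_\xi:\xi\in\C^K\}$ has real dimension $2K$.

\medskip
{\bf Step 2: The difference of two solutions.}
Suppose that two elements of the class satisfy $G-G'=y_\xi$. Put $v=U-U'$. Then
\[ F-F'=S+\calV v,\qquad S=(f-f')(x,|U|^2)\,U. \]
Here $\calV(t,x)$ is the real-linear map on $\C$ obtained by averaging the differential of $u\mapsto f'(x,|u|^2)u$ over the segment from $U'$ to $U$. By Lemma~\ref{L:reg}, $\calV$ and $\partial_t\calV$ are uniformly bounded. By \eqref{eq:c1}, \eqref{eq:c4}, \eqref{eq:Y} and \eqref{eq:y},
\begin{equation}\label{eq:S}
S=\kappa\,\zeta\,b\,\re(\Psi_\xi\bar U_*)\,U_*+O(K^{-1/2}|\xi|+\eps)\qquad\text{on }[-5r,5r]\times B.
\end{equation}
In particular, the $L^2$ norm of $S$ on this set is $O(|\xi|+\eps)$.

Let $D=F-F'$ for $|t|\le T_0$, and $D=0$ otherwise. By \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:y},
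\begin{equation}\label{eq:D}
\sup_t\|D(t)\|\lesssim d:=K^{1/2}|\xi|+\eps.
\end{equation}
The two formulas in \eqref{eq:nonrad} say that $U=\calK F$ and that $\int_\R e^{i(t-s)\Delta}F(s)\,ds=0$. By \eqref{eq:c3} and Cauchy's estimate, on $[-1,1]\times B$ we therefore have
\begin{align}
&v=\calK D+v_0,\qquad |v_0|+|\partial_tv_0|\lesssim\eps,\label{eq:ret}\\
&\Big|\int e^{i(t-s)\Delta}D(s)\,ds\Big|\le2\eps.\label{eq:norad}
\end{align}

Write $H^\alpha=H^\alpha(\R_t;L^2(B))$. The operator $\calK$ is a Fourier multiplier in $t$. Its symbol is $-(-\Delta-\tau-i0)^{-1}$, compressed to $B$. By the limiting absorption principle~\cite{Ag}, this has norm $O(\la\tau\ra^{-1/2})$ for all $\tau\in\R$. Hence $\calK$ maps $H^\alpha$ to $H^{\alpha+1/2}$. Multiplication by $\calV$ is bounded on $H^\alpha$ for $0\le\alpha\le1$.

Choose $\zeta_1\in C_c^\infty(-4r,4r)$ equal to one on $[-3r,3r]$, and $\zeta_2\in C_c^\infty(-5r,5r)$ equal to one on $[-4r,4r]$. From \eqref{eq:D} and \eqref{eq:ret} we get $\|\zeta_2v\|_{H^{1/2}}\lesssim d$. Using \eqref{eq:ret} once more, we write $\zeta_1v=v_1+v_2$, where
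\[ v_1=\zeta_1\calK(\zeta_2S),\qquad v_2=\zeta_1\calK(\calV\zeta_2v)+\zeta_1\calK\big((1-\zeta_2)D\big)+\zeta_1v_0. \]
The supports of $\zeta_1$ and $1-\zeta_2$ are disjoint, so the kernel of $\zeta_1\calK(1-\zeta_2)$ is smooth. It follows that
\begin{equation}\label{eq:v12}
\|v_1\|_{H^{1/2}}\lesssim|\xi|+\eps,\qquad\|v_2\|_{H^1}\lesssim d.
\end{equation}

\medskip
{\bf Step 3: The test function.}
Let $h(t)=\zeta(t)\sum_j\xi_je^{-i\tau_jt}$, so that $\|h\|_1\lesssim|\xi|$. With the convention $\hat h(\tau)=\int h(t)e^{i\tau t}\,dt$, we have $\hat h(\tau)=\sum_j\xi_j\hat\zeta(\tau-\tau_j)$. Define
\[
\Theta(s,y)=2\pi\int h(t)\,k(s-t,y,0)\,dt=\frac1{2\pi}\int_0^\infty\hat h(\tau)e^{-i\tau s}\,\frac{\sin(\sqrt\tau\,|y|)}{|y|}\,d\tau.
\]
The first integral is taken in the sense of distributions, and the equality is the Fourier representation of $k$ in polar coordinates. Evaluate the integral in \eqref{eq:norad} at $x=0$ and integrate it against $\bar h$. Since $D(s)$ is smooth and compactly supported, this gives
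\begin{equation}\label{eq:test}
|\la D,\Theta\ra|\lesssim\eps|\xi|.
\end{equation}
We need three properties of $\Theta$:
\begin{align}
&\|\Theta-\zeta\Psi_\xi\|_{L^2(\R\times B)}\lesssim K^{-1/2}|\xi|,\label{eq:T1}\\
&\|\Theta\|_{H^{-\alpha}}\lesssim K^{-\alpha}|\xi|\qquad(0\le\alpha\le1),\label{eq:T2}\\
&|\Theta(s,y)|\lesssim K^{-2}|\xi|\qquad(|s|\ge3r,\ y\in B).\label{eq:T3}
\end{align}
The time Fourier transform of $\Theta-\zeta\Psi_\xi$ is
\[ \sum_j\xi_j\,\hat\zeta(\tau-\tau_j)\,\frac{\sin(\sqrt{\tau_+}\,|y|)-\sin(\sqrt{\tau_j}\,|y|)}{|y|}, \]
where $\tau_+=\max(\tau,0)$. The quotient is at most $|\tau-\tau_j|/\sqrt{\tau_j}$ in absolute value. Since $\hat\zeta$ decays rapidly and the $\tau_j$ are equally spaced, \eqref{eq:T1} follows from Plancherel's theorem. In the same way, \eqref{eq:T2} follows from $\la\tau\ra^{-\alpha}\lesssim K^{-\alpha}\la\tau-\tau_j\ra^{\alpha}$ and $|y|^{-1}\in L^2(B)$. For \eqref{eq:T3}, integrate by parts three times in the first formula for $\Theta$, where $|s-t|\ge r$.

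\medskip
{\bf Step 4: Conclusion.}
Split
\[ \la D,\Theta\ra=\la\zeta_1S,\Theta\ra+\la\calV v_1,\Theta\ra+\la\calV v_2,\Theta\ra+\la(1-\zeta_1)D,\Theta\ra. \]
By \eqref{eq:S} and \eqref{eq:T1}, the first term equals $\kappa\Gamma(\xi)+O(K^{-1/2}|\xi|^2+\eps|\xi|)$. By \eqref{eq:v12} and \eqref{eq:T2}, the second term is $O(K^{-1/2}(|\xi|+\eps)|\xi|)$ and the third is $O(K^{-1}d|\xi|)$. By \eqref{eq:D} and \eqref{eq:T3}, the fourth is $O(K^{-2}d|\xi|)$. In view of \eqref{eq:Gamma}, \eqref{eq:test} and $|\kappa|\ge M^{-1}$,
\[ |\xi|^2\lesssim K^{-1/2}|\xi|^2+\eps|\xi|. \]
For large $K$ this gives $|\xi|\lesssim\eps$. By \eqref{eq:y}, $\|y_\xi\|_\infty\lesssim K^{1/2}\eps$, which is at most $K\eps$ for large $K$.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{T:radial} and~\ref{T:general}]
We first show that the projection of $\calX(M,x_0)$ to the variable $\gamma$ has probability zero. Take $\Lambda$ from Proposition~\ref{P:rad} and $A$ from Assumption~B3). Set
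\[ A_1=A\Lambda^{1/q}+2,\qquad\eta=A_1^{-q-1},\qquad\eps=\exp(-A_1K^{1/q}). \]
This $\eta$ determines $T_0$ and $C_2$, and we then let $K$ be large. By Lemma~\ref{L:classes}, there are at most $\exp(K^{1+1/q}+C_2\sqrt K)$ classes.

Fix one class. Its projection is compact, and hence measurable. The functions $\cos n\cdot w+\sin n\cdot w$ form an orthonormal basis of the real $L^2$ space of $\T^{q+1}$ with normalized measure. In the coordinates $\gamma_n$, the space $\calY$ thus becomes a $2K$-dimensional subspace $\tilde\calY$ that involves only the indices $|n|\le\Lambda K$. Write $\gamma=\gamma^\parallel+\gamma^\perp$, where $\gamma^\parallel$ is the orthogonal projection onto $\tilde\calY$. These two parts are independent, and $\gamma^\parallel$ is a standard Gaussian vector. Fix $\gamma^\perp$. By Proposition~\ref{P:rad}, the set of $\gamma^\parallel$ for which $\gamma$ lies in the projection of the class has diameter at most
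\[ \frac{K\eps}{\min_{|n|\le\Lambda K}a_n}\le\exp(-K^{1/q}) \]
when $K$ is large. A subset of $\R^{2K}$ with diameter $\delta$ has standard Gaussian measure at most $(2\delta)^{2K}(2\pi)^{-K}\le\delta^{2K}$. So the projection of the class has probability at most $\exp(-2K^{1+1/q})$. Summing over the classes, we find that the projection of $\calX(M,x_0)$ has probability at most
\[ \exp\big(-K^{1+1/q}+C_2\sqrt K\big). \]
This tends to zero as $K\to\infty$.

Now let $M$ run through the positive integers and $x_0$ through a countable dense subset of $B\setminus\{0\}$. Almost surely, $\sup_n|\gamma_n|/\la n\ra<\infty$ and $\gamma$ lies in none of the projections. Fix such a $\gamma$, and let $U$ be a nonradiative solution for some $f_0\in\calP$ and $\kappa\ne0$. If $\partial_t|U|^2$ did not vanish identically on $\R\times B$, then a time translate of $U$ would give an element of some $\calX(M,x_0)$ above $\gamma$. Hence $U$ is a standing wave by Lemma~\ref{L:static}.

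Finally, let $u$ be bounded in $H^1$ on $[0,\infty)$. By Lemma~\ref{L:limit} ii), every sequence of times tending to infinity has a subsequence along which $u(t)-e^{it\Delta}u_+$ converges in $\dot H^1$ to an element of $\calS_e$. This is \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:stab}]
Since $L_+$ is invertible, the implicit function theorem gives the branch $Q_\omega$. It contains all real profiles near $Q$ with frequency near $\mu$. Along it, $L_+\partial_\omega Q_\omega=-Q$ at $\omega=\mu$, and so
\[ \frac d{d\omega}E(Q_\omega)\Big|_{\omega=\mu}=\mu\la L_+^{-1}Q,Q\ra\ne0. \]
By orbital stability, $u$ is global and bounded in $H^1$, and every limit $\phi=U(0)$ in Lemma~\ref{L:limit} ii) is close in $H^1$ to the orbit of $Q$. We have shown that $\phi$ is a standing wave profile. Pairing its equation with $\phi$ shows that its frequency $\omega$ is close to $\mu$. The real operator $-\Delta+f(x,|\phi|^2)$ is a small perturbation of $L_--\mu$, so its eigenvalue $-\omega$ is simple. Thus $\phi$ is real up to a phase, and $\phi=e^{i\vartheta}Q_\omega$. The energy identity in \eqref{eq:strong} determines $\omega=\omega_+$ independently of the sequence of times, and the corollary follows.
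\end{proof}

\begin{remark}
The result can be stated without reference to a particular measure. Let $X$ be the Banach space of real functions on $\T^{q+1}$ with $\sum_n|\hat G(n)|\exp(A|n|^{1/q})<\infty$. For $q=1$ it consists of analytic functions. The choice $a_n=\exp(-2A|n|^{1/q})$ defines a measure with full support on $X$. Consider the set of $G\in X$ for which some $f_0\in\calP$ and $\kappa\ne0$ admit a nonradiative solution other than a standing wave. By Lemmas~\ref{L:limit}--\ref{L:static} it is a countable union of closed sets. We have shown that it is null, so it is meager. All its translates are null as well, because a fixed function can be adjoined to $\calP$. Its complement is therefore both residual and prevalent in the sense of Hunt, Sauer, Yorke~\cite{HSY}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975), 151--218.

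\bibitem{BP} V. S. Buslaev, G. S. Perelman, \emph{On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2, 164 (1995), 75--98.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CGP} C. Collot, P. Germain, E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.

\bibitem{CKK} A. Comech, A. Komech, E. Kopylova, \emph{Attractors of Hamiltonian nonlinear partial differential equations}, arXiv:2212.14152.

\bibitem{CS} P. Constantin, J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988), 413--439.

\bibitem{Cuc} S. Cuccagna, \emph{The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states}, Comm. Math. Phys. 305 (2011), 279--331.

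\bibitem{CM1} S. Cuccagna, M. Maeda, \emph{On small energy stabilization in the NLS with a trapping potential}, Anal. PDE 8 (2015), 1289--1349.

\bibitem{CM2} S. Cuccagna, M. Maeda, \emph{A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II}, arXiv:2009.00573.

\bibitem{ES} M. B. Erdo\u{g}an, W. Schlag, \emph{Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II}, J. Anal. Math. 99 (2006), 199--248.

\bibitem{FP} C. Foia\c{s}, G. Prodi, \emph{Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2}, Rend. Sem. Mat. Univ. Padova 39 (1967), 1--34.

\bibitem{HR} J. K. Hale, G. Raugel, \emph{Regularity, determining modes and Galerkin methods}, J. Math. Pures Appl. 82 (2003), 1075--1136.

\bibitem{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

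\bibitem{Kim} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{KT} A. N. Kolmogorov, V. M. Tikhomirov, \emph{$\eps$-entropy and $\eps$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959), no.~2, 3--86.

\bibitem{Kom} A. Komech, \emph{Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.

\bibitem{KK} A. I. Komech, A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007), 105--142.

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{On the finite dimensionality of bounded invariant sets for the Navier--Stokes system and other dissipative systems}, Zap. Nauchn. Sem. LOMI 115 (1982), 137--155.

\bibitem{LY} D. Li, K. Yang, \emph{The linearized cubic NLS has no embedded eigenvalue}, preprint, 2025.

\bibitem{LS} B. Liu, A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.

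\bibitem{Man} N. Mandache, \emph{Exponential instability in an inverse problem for the Schr\"odinger equation}, Inverse Problems 17 (2001), 1435--1444.

\bibitem{RS} M. Reed, B. Simon, \emph{Methods of modern mathematical physics IV: Analysis of operators}, Academic Press, 1978.

\bibitem{Sig} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{Sof} A. Soffer, \emph{Soliton dynamics and scattering}, International Congress of Mathematicians, Vol.~III, Eur. Math. Soc., 2006, 459--471.

\bibitem{SW} A. Soffer, M. I. Weinstein, \emph{Selection of the ground state for nonlinear Schr\"odinger equations}, Rev. Math. Phys. 16 (2004), 977--1071.

\bibitem{Tao1} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004), 1--48.

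\bibitem{Tao2} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.

\bibitem{Tao3} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential}, Dyn. Partial Differ. Equ. 5 (2008), 101--116.

\bibitem{TY} T.-P. Tsai, H.-T. Yau, \emph{Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions}, Comm. Pure Appl. Math. 55 (2002), 153--216.

\end{thebibliography}

\end{document}
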